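\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Isospectral finiteness in negative curvature]{Isospectral finiteness for non-resonant analytic surfaces of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

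\begin{document}

\begin{abstract}
The \emph{isospectral set} of a closed Riemannian surface consists of all surfaces with the same Laplace eigenvalues. It is known to be compact, and it is an old open problem whether it is finite. We prove finiteness among real-analytic negatively curved surfaces whose lengths of closed geodesics are \emph{non-resonant}. This condition allows multiplicities and arbitrarily small gaps in the length spectrum, and it fails only in infinite codimension. We also show that every such surface is locally determined by its spectrum among all analytic metrics of negative curvature.

The proof extracts from the spectrum the unmarked periods of the eigencomponents of the conformal factor. A twist inequality for eigenfunctions then produces boundedly many sequences of closed geodesics which detect every eigenfunction and whose marking is known up to a bounded ambiguity.
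\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1972, McKean \cite{McK} showed that only finitely many closed hyperbolic surfaces can share a given Laplace spectrum. There may be more than one, by the constructions of Vign\'eras \cite{Vig} and Sunada \cite{Sun}, and Sunada's construction works in variable curvature as well. For arbitrary metrics on a closed surface, Osgood, Phillips and Sarnak \cite{OPS} proved that isospectral sets are \emph{compact}. Whether they are \emph{finite} (see \cite{Sar}) is unknown, even in negative curvature. In this paper we prove finiteness for real-analytic metrics of negative curvature under one explicit condition on the lengths.

\subsection{Setting and main results}

All surfaces are closed, connected and oriented, and all Laplacians are nonnegative. Let $\cM$ be the class of surfaces $(M,g)$ with a real-analytic metric of negative curvature. Two surfaces are \emph{isospectral} if their Laplacians have the same eigenvalues with the same multiplicities.

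Closed geodesics are oriented and need not be primitive. We identify them with the nontrivial conjugacy classes of $\pi_1(M)$. Let $L(\gamma)$ be the length of $\gamma$, and let $\cC_L$ be the set of closed geodesics of length $L$. For a length $L$ put
\[
 \cS(L):=\bigl\{m\ge1:\ \cC_{mL}=\{\gamma^m:\gamma\in\cC_L\}\bigr\}.
\]
Thus $m\in\cS(L)$ when the length $mL$ is attained only by $m$-fold iterates. We call $(M,g)$ \emph{non-resonant} if $\cS(L)$ is infinite for every length $L$.

\begin{mainthm}[Isospectral finiteness]\label{Thm:A}
Let $(M,g)\in\cM$ be non-resonant. Up to isometry, only finitely many non-resonant surfaces in $\cM$ are isospectral to $(M,g)$. Moreover, only finitely many metrics of class $\cM$ conformal to $g$, resonant or not, are isospectral to $g$.
\end{mainthm}

In the local problem, non-resonance is required of the reference metric alone.

\begin{mainthm}[Local spectral rigidity]\label{Thm:B}
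Let $(M,g)\in\cM$ be non-resonant. There is $\eps>0$ such that every $(M,g')\in\cM$ which is isospectral to $(M,g)$ and satisfies $e^{-2\eps}g\le g'\le e^{2\eps}g$ is isometric to $(M,g)$.
\end{mainthm}

\begin{remark}[On non-resonance]
Suppose that only finitely many primitive closed geodesics have length in $\mathbb QL$. Write these lengths as $La_j/b_j$ in lowest terms. An iterate of length $pL$ has order $pb_j/a_j$, so every prime $p>\max a_j$ belongs to $\cS(L)$. A resonant metric therefore has infinitely many primitive closed geodesics with commensurable lengths.

The differentials of the lengths of distinct unoriented primitive geodesics with respect to the conformal factor are mutually singular measures, and so are linearly independent. Hence, for every $n$, the resonant metrics lie in countably many submanifolds of codimension $n$. The finiteness of commensurability classes passes to finite covers. Thus Sunada pairs over a typical base are non-resonant, and ``finitely many'' in Theorem~\ref{Thm:A} cannot be replaced by ``one''.
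\end{remark}

Theorem~\ref{Thm:A} follows from the next two results. Write $(M,g)=(\Sigma,\rho\,g_0)$, where $\Sigma=\Gamma\backslash\Hy$ carries the hyperbolic metric $g_0$. Let $\ell(\gamma)$ be the length of the \emph{hyperbolic} geodesic in the class $\gamma$. The integral $I_\gamma(F)$ of a function $F$ along this geodesic is called its \emph{period}. For an eigenvalue $\lambda$ of the hyperbolic Laplacian $\Delta_0$, let $\rho_\lambda$ be the projection of $\rho$ to the corresponding eigenspace. The \emph{unmarked period spectrum} of $\rho$ is the multiset
\[
 \bigl\{\bigl(\ell(\gamma),(I_\gamma(\rho_\lambda))_{\lambda\ge0}\bigr):\gamma\text{ primitive}\bigr\},
\]
where $\rho_\lambda:=0$ if $\lambda$ is not an eigenvalue.

\begin{mainthm}[The spectrum determines the periods]\label{Thm:C}
Let $M,M'\in\cM$ be isospectral, with $M$ non-resonant. Suppose that $M'$ is non-resonant or conformally equivalent to $M$. Then their conformal factors have the same unmarked period spectrum.
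\end{mainthm}

\begin{mainthm}[Finiteness for unmarked periods]\label{Thm:D}
On any hyperbolic surface $\Sigma$, only finitely many smooth real functions have a given unmarked period spectrum.
\end{mainthm}

\begin{remark}[On the hypotheses]
Theorem~\ref{Thm:D} is unconditional. It covers arithmetic surfaces, where the multiplicities of lengths grow exponentially. Analyticity and non-resonance serve only to read geometric data from the wave trace. We do not settle the finiteness problem for merely smooth metrics or for resonant ones.
\end{remark}

\subsection{Earlier work on the problem}

In constant curvature, McKean's theorem is complemented by Wolpert's theorem that a generic hyperbolic surface is determined by its spectrum \cite{Wol}. Both concern a finite-dimensional moduli space. In variable negative curvature, Guillemin and Kazhdan \cite{GK} excluded isospectral deformations. Together with the compactness of \cite{OPS}, this still leaves room for a convergent sequence or a Cantor set of isospectral metrics. Otal \cite{Ot} and Croke \cite{Cr} recovered the metric from the lengths marked by homotopy classes, but the wave trace \cite{DG} gives the lengths without a marking.

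Guillemin \cite{Gui} and Zelditch \cite{Z1} showed that the spectrum determines the quantum Birkhoff normal forms of nondegenerate closed geodesics when the length spectrum is simple; see also Iantchenko, Sj\"ostrand and Zworski \cite{ISZ}. We use their trace formula and their method of passing to high iterates.

The results closest to ours are local. Sharafutdinov \cite{Sha} proved that a hyperbolic metric is locally determined by its Laplace spectrum, and Humbert \cite{Hum} obtained the analogue for the length spectrum of a hyperbolic surface. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO} proved local length spectrum rigidity for negatively curved metrics with exponentially separated lengths. Drach and Kaloshin \cite{DK} showed that exponential separation is prevalent in high finite smoothness. These results do not require analyticity, so Theorem~\ref{Thm:B} does not contain them. On the other hand, Theorem~\ref{Thm:B} needs no lower bound on the gaps between lengths. We know of no earlier global finiteness theorem for isospectral surfaces of variable negative curvature.

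Several ideas in the proof have well-known precedents. A non-crossing property forces low complexity for simple geodesics \cite{BS} and in ergodic optimization \cite{BR,GS}. The logarithmic term in our twist inequality is of the kind studied by Hurder and Katok \cite{HK}. Summation over gaps follows Bonahon \cite{Bon}, and alternating sums over four closed geodesics are a form of Otal's cross-ratio. Unit equations were applied to products of cyclic groups in \cite{CRRZ}.

\subsection{Strategy of the proof of Theorem~\ref{Thm:D}}

Each eigenspace is finite-dimensional, so there are finitely many possibilities for each component $\rho_\lambda$. The difficulty is to control all the components at once. We proceed as follows.
\begin{enumerate}
\item \emph{Fix one component.} We may assume that all the functions in question share a component $V=\rho_\lambda\ne0$ with $\lambda>0$. The unknown permutations of closed geodesics then preserve $\ell$ and $I_\gamma(V)$.
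\item \emph{Maximize the average of $V$.} The eigenvalue equation gives a twist inequality, which makes the maximizing set \emph{monotone}. A monotone set resembles a geodesic lamination: it has finitely many gaps modulo $\Gamma$.
\item \emph{Bound the ambiguity.} A closed geodesic of length $O(q)$ within distance $e^{-q}$ of this set has boundedly many partners with the same length and the same period of $V$. If the recurrent part of the set consists of closed orbits, we work with one of them and a homoclinic orbit.
\item \emph{Construct test geodesics.} For each $q$ we choose a bounded set $\cT_q$ of such geodesics. An eigenfunction $H$ whose periods vanish on infinitely many $\cT_q$ has an obstruction attached to each gap. If $H\ne0$, every obstruction vanishes to finite order, and four test geodesics isolate the dominant one. This is a contradiction.
\item \emph{Count.} The number of possible markings on $\cT_q$ is bounded independently of $q$. This bounds the number of functions.
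\end{enumerate}

\subsection{Plan of the paper}
Section~\ref{Sec:Prelim} fixes coordinates and recalls standard facts. Section~\ref{Sec:Wave} proves Theorem~\ref{Thm:C} and is independent of the dynamical part. Section~\ref{Sec:Mono} describes monotone sets, Section~\ref{Sec:Partners} bounds the number of partners, and Section~\ref{Sec:Test} constructs the test geodesics. Theorems~\ref{Thm:A}, \ref{Thm:B} and \ref{Thm:D} are proved in Section~\ref{Sec:Proofs}.

\section{Preliminaries on the geodesic flow}\label{Sec:Prelim}

\subsection{Charts and the Casimir operator}
Let $G=\mathrm{PSL}_2(\R)$, with a left-invariant metric, so that $T^1\Sigma=\Gamma\backslash G$. Functions on $\Sigma$ are lifted to $G$. The preimage in $G$ of a set $\Lambda\subset T^1\Sigma$ is denoted by $\wt\Lambda$. Put
\[
 a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
 k(s,u)=\frac1{\sqrt{1-su}}\begin{pmatrix}1&s\\u&1\end{pmatrix}\quad(su<1),
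\]
and $n_s=k(s,0)$, $\bar n_u=k(0,u)$. The geodesic flow is $x\mapsto xa_t$. We have $k(s,u)^{-1}=k(-s,-u)$ and
\begin{equation}\label{eq:k}
\begin{gathered}
 k(s,u)a_t=a_t\,k(se^{-t},ue^t),\\
 k(s,u)=\bar n_u\,n_{s/(1-su)}\,a_{-\log(1-su)}=n_s\,\bar n_{u/(1-su)}\,a_{\log(1-su)} .
\end{gathered}
\end{equation}
The \emph{chart at $x\in G$} assigns the coordinates $(s,u)$ to the geodesic through $xk(s,u)$. The coordinate $s$ records its backward endpoint, and $u$ records its forward endpoint. A change of chart acts on $s$ and on $u$ separately, by M\"obius maps. The Liouville measure is $(1-su)^{-2}ds\,du$. If two geodesics have small coordinates $(s_1,u_1)$ and $(s_2,u_2)$, then in a chart centred on the first, the coordinates of the second have product
\begin{equation}\label{eq:cross}
 \frac{(s_2-s_1)(u_2-u_1)}{(1-s_1u_2)(1-s_2u_1)} .
\end{equation}

Let $X,S,U$ be the left-invariant vector fields generating $a_t,n_s,\bar n_u$. Then $[X,S]=S$, $[X,U]=-U$ and $[S,U]=2X$. The Casimir operator
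\[
 \Omega=X^2+\tfrac12(SU+US)=X^2+X+US
\]
commutes with all three. It equals $-\Delta_0$ on functions lifted from $\Sigma$. On flow-invariant functions it equals $(1-su)^2\partial_s\partial_u$ in every chart.

\subsection{Chains and periods}
Let $\Lambda\subset T^1\Sigma$ be closed and invariant. A \emph{$\delta$-chain} in $\Lambda$ consists of points $x_0,\dots,x_n\in\Lambda$ and times $t_j\ge1$ with $d(x_ja_{t_j},x_{j+1})\le\delta$. The passages from $x_ja_{t_j}$ to $x_{j+1}$ are its \emph{jumps}, and $\sum t_j$ is its \emph{duration}. It is \emph{closed} if $x_n=x_0$. The set $\Lambda$ is \emph{chain transitive} if any two of its points are joined by $\delta$-chains in $\Lambda$ for every $\delta$. The chain recurrent set of the flow on any closed invariant set is a disjoint union of chain transitive classes \cite{Con}.

We use three standard facts.
\begin{enumerate}
\item[(F1)] \emph{Shadowing.} For small $\delta$, a closed $\delta$-chain of duration $T$ is shadowed by a closed geodesic of length $T+O(\delta T)$. At a point of the chain the distance is $O(\sum_j\delta_je^{-\tau_j})$. Here $\delta_j$ are the sizes of the jumps of the periodically extended chain, and $\tau_j$ are their time distances from that point.
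\item[(F2)] \emph{Injectivity} \cite{GK}. A smooth function on $\Sigma$ whose periods all vanish is zero.
\item[(F3)] \emph{Sub-actions} \cite{LT}. Let $V$ be smooth, and let $\beta$ be the maximum of $\int V\,d\mu$ over invariant probability measures. There is a H\"older function $b$ on $T^1\Sigma$, differentiable along the flow, such that $E:=\beta-V+Xb$ is H\"older and nonnegative.
\end{enumerate}
We also use a consequence of \eqref{eq:k}. If two geodesics pass near $x$ and stay at bounded distance during the preceding time $\tau$, then their $s$-coordinates in the chart at $x$ differ by $O(e^{-\tau})$. The same holds for the following time $\tau$ and the $u$-coordinates.

\section{From the spectrum to the periods (Proof of Theorem~\ref{Thm:C})}\label{Sec:Wave}

\subsection{Analyticity of orbital integrals}
Let $(M,g)\in\cM$. In this subsection $d=d(x,y)$ is the distance on the universal cover $\wt M$, and $W(t,x,y)$, $t>0$, is the kernel of $\sin(t\sqrt\Delta)/\sqrt\Delta$ on $\wt M$.

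\begin{lemma}[The analytic wave kernel]\label{Lem:Had}
We have $W=(t^2-d^2)_+^{-1/2}B(t,x,y)$, where $B$ is real-analytic near the set $\{t\ge d,\ t>0\}$ and positive where $t=d$.
\end{lemma}

\begin{proof}
The Hadamard series is defined on all of $\wt M$ \cite{Ber}. It is
\[
 \frac1{2\pi}\sum_{k\ge0}\frac{k!}{(2k)!}\,b_0f_k\cdot(t^2-d^2)_+^{k-1/2}.
\]
Here $b_0>0$ is the inverse square root of the Jacobian of $\exp_x$, and in normal coordinates $y=\exp_xv$,
\[
 f_0=1,\qquad f_{k+1}(v)=\int_0^1\tau^k(Pf_k)(\tau v)\,d\tau,\qquad Pf=-b_0^{-1}\Delta(b_0f).
\]
Convergence near the diagonal is classical \cite{Had,Z2}. We check it for $d\le R$, with $R$ arbitrary.

The coefficients of $P$ extend holomorphically to a convex complex neighbourhood $\mathcal O$ of the ball $|v|\le2R$, with $x$ as a local holomorphic parameter. We claim that $|f_k|\le C^kk!\,(1-r)^{-2k}$ on $r\mathcal O$ for all $r<1$. This is clear for $k\le1$. For $k\ge1$, Cauchy's estimate between the radii $r$ and $r+(1-r)/(k+1)$ gives
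\[
 |Pf_k|\le C'(k+1)^2C^kk!\,(1-r)^{-2k-2}\quad\text{on }r\mathcal O.
\]
The integration gains a factor $1/(k+1)$, and the claim follows if $C\ge C'$.

So the series converges to an exact fundamental solution in a region $\{t<R,\ t^2-d^2<\eps\}$. This region contains the causal past of each of its points, because $t-d$ and $t+d$ do not increase towards the past. By finite propagation speed, the sum equals $W$ there.

It remains to see that $W$ is analytic for $t>d$. It solves the wave equation both in $(t,x)$ and in $(t,y)$. Hence any covector in its analytic wave front set is characteristic for both operators and has nonzero time component. The analytic wave front set is invariant along the bicharacteristics of $\partial_t^2+\Delta_y$ \cite{Hor}. Followed backwards, such a bicharacteristic enters the region $0<t^2-d^2<\eps$, where $W$ is analytic.
\end{proof}

For a closed geodesic $\gamma$, with centralizer $\Gamma_\gamma$ in $\pi_1(M)$, put
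\[
 W_\gamma(t)=\int_{\Gamma_\gamma\backslash\wt M}W(t,x,\gamma x)\,dx,\qquad
 \Theta_\gamma(\tau)=\int_{\Gamma_\gamma\backslash\wt M}e^{-\tau\Delta}(x,\gamma x)\,dx .
\]

\begin{lemma}[Orbital integrals]\label{Lem:Orb}
We have $W_\gamma=\mathbf 1_{\{t>L(\gamma)\}}A_\gamma$, where $A_\gamma$ is real-analytic near $[L(\gamma),\infty)$ and $A_\gamma(L(\gamma))>0$.
\end{lemma}

\begin{proof}
Put $L=L(\gamma)$. Use Fermi coordinates $(\sigma,r)$ on the annulus $\Gamma_\gamma\backslash\wt M$, where $r$ is the signed distance to the closed geodesic. By negative curvature, $d(x,\gamma x)^2$ is convex in $r$ and has a nondegenerate minimum $L^2$ at $r=0$. Thus $y=\operatorname{sgn}(r)(d(x,\gamma x)^2-L^2)^{1/2}$ can replace $r$ as a global analytic coordinate. For $t>L$ we get
\[
 W_\gamma(t)=\int\!\!\int_{-1}^1\wt B\bigl(t,\sigma,z\sqrt{t^2-L^2}\bigr)\frac{dz\,d\sigma}{\sqrt{1-z^2}},
\]
where $\wt B$ is $B$ times the Jacobian. The right-hand side is analytic and even in $\sqrt{t^2-L^2}$, so it extends analytically across $t=L$.
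\end{proof}

On $t>0$, the trace of $\sin(t\sqrt\Delta)/\sqrt\Delta$ on $M$ equals $\sum_\gamma W_\gamma$ plus a smooth function. By Lemma~\ref{Lem:Orb}, the spectrum determines the set of lengths. The jumps of the derivatives at $t=L$ determine the Taylor series of $\sum_{\gamma\in\cC_L}A_\gamma$, and therefore the whole function $\sum_{\gamma\in\cC_L}W_\gamma$.

Next,
\[
 \Theta_\gamma(\tau)=\frac1{2\sqrt\pi\,\tau^{3/2}}\int_0^\infty te^{-t^2/4\tau}W_\gamma(t)\,dt ,
\]
where the integral is a limit of smooth truncations. Indeed, the corresponding identity holds for the operators. Its part with $t\approx n$ has a kernel of size $O(e^{-cn^2})$, which contributes only on a part of the annulus of area $e^{O(n)}$.

We use the formula of Wang and Xue for the mass of Brownian loops in a free homotopy class \cite[Lemma~1.1]{WX}; they credit the case of closed surfaces to Le Jan. If $\gamma$ is the $n(\gamma)$-fold iterate of a primitive class, then for any metric conformal to $g_0$,
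\begin{equation}\label{eq:WX}
 \int_0^\infty\Theta_\gamma(\tau)\frac{d\tau}\tau=\frac1{n(\gamma)}\,\frac1{e^{\ell(\gamma)}-1}.
\end{equation}
Consequently, isospectral surfaces in $\cM$ have the same numbers
\begin{equation}\label{eq:mass}
 \cB(L):=\sum_{\gamma\in\cC_L}\frac1{n(\gamma)}\,\frac1{e^{\ell(\gamma)}-1}.
\end{equation}

\subsection{Separating geodesics of equal length}
We recall the trace formula in quantum Birkhoff normal form; see \cite{Z1} and \cite[\S2 and Proposition~3.1]{ISZ}. Let $\gamma$ be primitive of length $L$, and let $e^{\pm J}$, $J=J(\gamma)>0$, be the eigenvalues of its Poincar\'e map. There are polynomials $P_1,P_2,\dots$ such that the formal series
\[
 \Phi_\gamma(k)=-\bigl(k+\tfrac12\bigr)J+\sum_{l\ge1}P_l(k)\,\xi^{-l}
\]
satisfy, for every $m\ge1$,
\begin{equation}\label{eq:BNF}
 e^{imL\xi}\sum_{j\ge0}A_{\gamma^m}^{(j)}(mL)\Bigl(\frac i\xi\Bigr)^j
 =\frac1{2im}\,\partial_\xi\Bigl(e^{imL\xi}\sum_{k\ge0}e^{m\Phi_\gamma(k)}\Bigr).
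\end{equation}
The expression differentiated on the right is the trace of the $m$th power of the quantum monodromy operator at frequency $\xi$. The left-hand side is the Fourier expansion of the singularity of $W_{\gamma^m}'$. To identify this singularity with the microlocal contribution of $\gamma^m$, insert a pseudodifferential cutoff near $\gamma^{\pm1}$ into the trace and unfold. Only the classes $\gamma^{\pm m}$ are then singular at $mL$, and they contribute equally.

Let $M,M'$ be as in Theorem~\ref{Thm:C}.

\begin{lemma}[Matching the lengths]\label{Lem:Match1}
There is a bijection between the primitive closed geodesics of $M$ and $M'$ which preserves $L$ and $\ell$. In particular, the two surfaces have the same sets $\cS(L)$.
\end{lemma}

\begin{proof}
Pair off as many primitive geodesics with equal $(L,\ell)$ as possible. Delete them and their iterates. The sums \eqref{eq:mass} over the remaining geodesics still agree.

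Suppose that something remains, and take a remaining primitive geodesic $\gamma'$ with the least $\ell$ on the two surfaces. We may assume that it lies on $M'$. If both surfaces are non-resonant, this holds by symmetry. If they are conformally equivalent, it holds because the remaining multisets of values of $\ell$ coincide.

Put $L=L(\gamma')$, and let $m\to\infty$ in the set $\cS(L)$ of $M$. The remaining sum at $mL$ is at least $m^{-1}e^{-m\ell(\gamma')}$ on $M'$. On $M$ it consists of $m$th powers of remaining elements of $\cC_L$. So one of these elements, say $\gamma$, has $\ell(\gamma)\le\ell(\gamma')$. By minimality, $\gamma$ is primitive and $\ell(\gamma)=\ell(\gamma')$. Then $\gamma$ and $\gamma'$ could have been paired, a contradiction.
\end{proof}

\begin{lemma}[Matching the normal forms]\label{Lem:Match2}
There is a bijection between the primitive closed geodesics of $M$ and $M'$ which preserves $L$ and $\Phi$.
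\end{lemma}

\begin{proof}
We argue by induction on the length $L$. Delete the shorter primitive geodesics, which are already matched, and all pairs of length $L$ with equal $\Phi$. Let $\mathcal R,\mathcal R'$ be the remaining primitive geodesics of length $L$. The operator $\partial_\xi$ is injective on $e^{imL\xi}\,\mathbb C[[\xi^{-1}]]$, so \eqref{eq:BNF} gives
\[
 \sum_{\gamma\in\mathcal R}\sum_{k\ge0}e^{m\Phi_\gamma(k)}
 =\sum_{\gamma'\in\mathcal R'}\sum_{k\ge0}e^{m\Phi_{\gamma'}(k)},\qquad m\in\cS(L).
\]
On each side, the coefficient of a given power of $\xi^{-1}$ has the form $\sum_\alpha Q_\alpha(m)e^{-\alpha m}$. The exponents $\alpha$ lie in finitely many arithmetic progressions. The $Q_\alpha$ are polynomials of bounded degree whose coefficients grow polynomially in $\alpha$. Letting $m\to\infty$ in $\cS(L)$, we see that each $Q_\alpha$ is the same on both sides. Hence, for each $\alpha$, the finitely many series $\Phi_\gamma(k)$ with constant term $-\alpha$ have the same power sums on both sides. They therefore form the same multiset.

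Suppose that $\mathcal R\cup\mathcal R'$ is nonempty, and take its element with the least $J$, say $\gamma\in\mathcal R$. Let $p=2k+1$ be a large prime. Then $\Phi_\gamma(k)=\Phi_{\gamma'}(k')$ for some $\gamma'\in\mathcal R'$ and some $k'$. Thus $J(\gamma')/J(\gamma)=p/(2k'+1)\ge1$. Only finitely many ratios occur, so for large $p$ this forces $k'=k$. Some $\gamma'$ serves for infinitely many $k$. Since the $P_l$ are polynomials, $\Phi_\gamma=\Phi_{\gamma'}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Let $\gamma,\gamma'$ correspond under Lemma~\ref{Lem:Match2}. By \eqref{eq:BNF} and Lemma~\ref{Lem:Orb}, $W_{\gamma^m}=W_{\gamma'^m}$ for all $m$. Hence $\Theta_{\gamma^m}=\Theta_{\gamma'^m}$. By \eqref{eq:WX}, $\ell(\gamma)=\ell(\gamma')=:\ell$.

Realize $\Hy$ as the strip of points $\zeta=t+i\theta$, $0<\theta<\pi$, with metric $|d\zeta|^2/\sin^2\theta$ and with $\gamma\zeta=\zeta+\ell$. The time integral of the heat kernel is the Green function, which is conformally invariant. Its value at $(\zeta,\zeta+m\ell)$ is $\sum_{k\ge1}(\pi k)^{-1}e^{-km\ell}\sin^2k\theta$. With $R_\gamma(\theta)=\int_0^\ell\rho(t+i\theta)\,dt$, we obtain
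\[
 \int_0^\infty\Theta_{\gamma^m}(\tau)\,d\tau
 =\sum_{k\ge1}\frac{e^{-km\ell}}{\pi k}\int_0^\pi\frac{\sin^2k\theta}{\sin^2\theta}\,R_\gamma(\theta)\,d\theta .
\]
Letting $m\to\infty$, we recover each integral on the right. The quotient $\sin^2k\theta/\sin^2\theta$ is a polynomial of degree $k-1$ in $\cos^2\theta$. Hence the function $R_\gamma(\theta)+R_\gamma(\pi-\theta)$ is the same for $\gamma$ and $\gamma'$.

Let $p_\tau$ be the heat kernel of $\Hy$. Then
\[
 \sum_\lambda e^{-\tau\lambda}I_\gamma(\rho_\lambda)=I_\gamma(e^{-\tau\Delta_0}\rho)
 =\int_0^\pi\Bigl(\int_\R p_\tau\bigl(t+\tfrac{i\pi}2,\,i\theta\bigr)dt\Bigr)\frac{R_\gamma(\theta)}{\sin^2\theta}\,d\theta .
\]
The weight is symmetric under $\theta\mapsto\pi-\theta$. So the Dirichlet series on the left is the same for $\gamma$ and $\gamma'$, and so are its coefficients.
\end{proof}

\section{Monotone invariant sets}\label{Sec:Mono}

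From now until Section~\ref{Sec:Proofs} we work on a fixed hyperbolic surface $\Sigma$. A nonempty closed invariant set $\Lambda\subset T^1\Sigma$ is \emph{monotone} if, for some $\eps_0>0$, the products $su$ with
\[
 x\in\wt\Lambda,\qquad xk(s,u)\in\wt\Lambda,\qquad |su|\le\eps_0
\]
are all nonpositive or all nonnegative. For $x\in G$ put
\[
 Z_x(r)=\{(s,u)\in[-r,r]^2:xk(s,u)\in\wt\Lambda\}.
\]
By \eqref{eq:cross}, for small $r$ this compact set has a total order along which both coordinates are monotone. A \emph{gap} is a pair of geodesics which are consecutive in this order. Equivalently, the coordinate rectangle spanned by the pair contains no other geodesic of $\wt\Lambda$; this property does not depend on the chart. The \emph{width} of a gap in a chart is the $\ell^1$-distance between its two points.

A gap whose geodesics have the same backward endpoint is a \emph{fork}. It can be written as the pair of geodesics through $v$ and $v\bar n_1$, and we denote it by $v\in G$. A gap whose geodesics have the same forward endpoint is a \emph{join}. It is the pair through $w$ and $wn_1$, and we denote it by $w$.

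\begin{lemma}[Structure of the gaps]\label{Lem:Gaps}
Let $\Lambda$ be monotone. There are $r_0,C>0$ such that the following holds for all the sets $Z_x:=Z_x(r_0)$ and all $q\ge1$.
\begin{enumerate}
\item[(i)] The $\ell^1$-distance between two points of $Z_x$ is the sum of the widths of the gaps between them.
\item[(ii)] Every gap of $Z_x$ is a fork or a join, and there are finitely many of them modulo $\Gamma$.
\item[(iii)] At most $Cq$ gaps of $Z_x$ have width at least $e^{-q}$. The others have total width at most $Ce^{-q}$.
\item[(iv)] There are finitely many $y_i\in\Lambda$, independent of $q$, such that every point of $\Lambda$ is within $Ce^{-q}$ of some $y_ia_t$ with $|t|\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\Lambda\ne T^1\Sigma$. By ergodicity of the Liouville measure, the endpoints of geodesics of $\wt\Lambda$ form a null set. So both projections of $Z_x$ are null, which gives (i).

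Choose a small $r_1$ such that all $Z_x(10r_1)$ are ordered. A gap of $Z_x(r_1)$ is a pair $y,yk(s,u)$ with $|su|\le5r_1^2$. Moving $y$ along the flow, we arrange that $\max(|s|,|u|)=3r_1$. Moving it by $\Gamma$, we bring it very close to one of finitely many points $x'$. The pair is then a gap of $Z_{x'}(10r_1)$ of width at least $r_1$, and there are at most $40$ of these. This proves finiteness. For small $r_0$, the finitely many classes with $su\ne0$ do not occur in $Z_x(r_0)$. This proves (ii).

If a fork $v$ has width in $[e^{-j-1},e^{-j}]$ in $Z_x$, then $va_{-j}$ lies at bounded distance from $x$. By (ii) and the discreteness of $\Gamma$, there are boundedly many such forks for each $j$. The same holds for joins, and (iii) follows.

By (i) and (iii), every point of $Z_x$ is within $Ce^{-q}$ of the least point of $Z_x$ or of an end of a gap of width at least $e^{-q}$. Such an end is reached in time at most $q+O(1)$ from one of the vectors $v,v\bar n_1,w,wn_1$. Finitely many flow boxes cover $T^1\Sigma$, so (iv) follows.
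\end{proof}

\begin{lemma}[Short chains]\label{Lem:Short}
Let $\Lambda$ be monotone, chain transitive, and not a closed orbit. Put $\delta=e^{-q}$.
\begin{enumerate}
\item[(i)] Any two points of $\Lambda$ are joined by a $\delta$-chain of duration $O(q)$. For a fixed $c>0$, a multiple of any closed $c\delta$-chain is $O(\delta)$-close to a closed $\delta$-chain which splits into closed $\delta$-chains of duration $O(q)$.
\item[(ii)] $\Lambda$ has both a fork and a join.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Gaps}(iv), there is a set $Y\subset\Lambda$ of $O(q)$ points such that each point of $\Lambda$ is within $c\delta$ of some $ya_t$ with $y\in Y$ and $|t|\le1$. Sample a long $c\delta$-chain at time intervals between $10$ and $20$, and replace each sample by the corresponding $y$. If $c$ is small, we get a $\delta$-chain through points of $Y$ with bounded times. Cutting it at repeated points proves (i).

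Suppose that there is no join. By Lemma~\ref{Lem:Gaps}(i), $Z_x\subset\{s=0\}$ for all $x\in\wt\Lambda$. Thus $\Lambda$ is covered by finitely many sets $\{x\bar n_ua_t:|u|,|t|\le r_0\}$. Apply $a_{-T}$ and let $T\to\infty$. We find that $\Lambda$ lies in finitely many orbit segments. So it is a finite union of closed orbits, and by chain transitivity a single one. This contradiction gives a join. The argument for forks is symmetric.
\end{proof}

\section{Closed geodesics with few partners}\label{Sec:Partners}

Fix a real function $V\ne0$ with $\Delta_0V=\lambda V$ and $\lambda>0$. A closed geodesic $\gamma'$ is a \emph{partner} of $\gamma$ if $\ell(\gamma')=\ell(\gamma)$ and $I_{\gamma'}(V)=I_\gamma(V)$. We say that $\gamma$ is \emph{$(K,q)$-adapted} to $\Lambda$ if it shadows a closed $Ke^{-q}$-chain in $\Lambda$ of duration at most $Kq$.

\begin{prop}[Bounded ambiguity]\label{Prop:Partners}
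There is a monotone chain transitive set $\Lambda$, not a closed orbit, with the following property. For every $K$ there is $N$ such that, for all large $q$, every closed geodesic which is $(K,q)$-adapted to $\Lambda$ has at most $N$ partners.
\end{prop}

\subsection{The twist inequality}
Take $\beta,b,E$ from (F3), and let $\alpha\le1$ be a H\"older exponent for $b$ and $E$. Since $V$ has mean zero, $\beta$ is the mean of $E$. If $\beta=0$, then $E=0$ and all periods of $V$ vanish, contrary to (F2). So $\beta>0$.

Let $\cA$ be the union of the orbits on which $E$ vanishes identically. It is closed and contains the support of every maximizing measure. The \emph{excess}
\[
 \cE(\gamma):=I_\gamma(E)=\beta\ell(\gamma)-I_\gamma(V)
\]
is the same for $\gamma$ and for its partners.

\begin{lemma}[Twist]\label{Lem:Twist}
There are $\eps_0,C>0$ with the following property. Let $x\in\wt\cA$ and $p=xk(s,u)$ with $|su|\le\eps_0$. Suppose that the integral of $E$ over every unit segment of the orbit of $p$ is at most $\kappa$. Then $su\le C\kappa$. In particular, $\cA$ is monotone.
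\end{lemma}

\begin{proof}
Assume $su>0$. Moving along the flow, we arrange that $|s|=|u|=e^{-T_0}$. For a function $F$ put
\[
 \square F(t)=F(xk(s,u)a_t)-F(xn_sa_t)-F(x\bar n_ua_t)+F(xa_t).
\]
The mixed derivative of $V(yk(s,u))$ at the origin is $\frac12(SU+US)V(y)=-(\lambda V+X^2V)(y)$. Hence, by \eqref{eq:k}, for $|t|\le T_0$,
\[
 \square V(t)=-su\,\bigl[(\lambda V+X^2V)(xa_t)+O(e^{|t|-T_0})\bigr].
\]
Along the orbit of $x$ we have $V=\beta+Xb$. Therefore
\[
 \int_{-T_0}^{T_0}\square V\,dt=-2\lambda\beta T_0\,su+O(su).
\]

Put $T=2T_0/\alpha$. For $t\ge T_0$, the four orbits form two pairs at distance $O(e^{-T_0-t})$, after a time shift $O(su)$ in one pair; see \eqref{eq:k}. Thus $\int_{T_0}^T\square V\,dt=O(su)$. Also $\square b(T)=O(su)$, because $b$ is $\alpha$-H\"older and $Xb$ is bounded. The same holds for negative times. We conclude that
\[
 2\lambda\beta T_0\,su-O(su)=\int_{-T}^T\square E\,dt\le\int_{-T}^TE(pa_t)\,dt\le(2T+1)\kappa .
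\]
If $\eps_0$ is small, then $T_0$ is large, and the claim follows. For $p\in\wt\cA$ we can take $\kappa=0$.
\end{proof}

\begin{lemma}[The excess controls the distance]\label{Lem:Dist}
A closed geodesic $\gamma$ with sufficiently small excess stays within $C\cE(\gamma)^{1/2}$ of $\cA$.
\end{lemma}

\begin{proof}
Let $Z_p$ refer to the set $\cA$. If $\cE(\gamma)$ is small, then $E$ is uniformly small on $\gamma$. By compactness, $\gamma$ then lies in a small neighbourhood of $\cA$. Choose $p$ on a lift of $\gamma$ at which
\[
 r:=\min\{\max(|s|,|u|):(s,u)\in Z_p\}
\]
is largest. The number $r$ is small, and we may assume that $r>0$. Maximality, applied at the times $\pm\log10$, gives points $(s_1,u_1),(s_2,u_2)\in Z_p$ with
\[
 |s_1|,|u_2|\le r/10,\qquad r\le|u_1|,|s_2|\le10r .
\]
By Lemma~\ref{Lem:Twist}, $(s_2-s_1)(u_2-u_1)\le0$. So $u_1$ and $s_2$ have the same sign, say positive.

The same lemma gives $su\le C\cE(\gamma)$ at all points of $Z_p$ between these two. Suppose that $C\cE(\gamma)<r^2/2$. Then each such point has either $u\ge r$ and $s<r/2$, or $s\ge r$ and $u<r/2$. These alternatives define disjoint nonempty compact sets. Hence some gap has one end in each. Its ends differ in both coordinates, contrary to Lemma~\ref{Lem:Gaps}(ii).
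\end{proof}

\subsection{Lengths in products of cyclic groups}
An \emph{$r$-product} is a set $\langle A_1\rangle B_1\cdots\langle A_r\rangle B_r$ with $A_i,B_i\in\Gamma$ and $A_i$ primitive. We use the theorem of Evertse, Schlickewei and Schmidt \cite{ESS}: an equation $c_1x_1+\dots+c_nx_n=1$ with $c_i\in\mathbb C^*$ has at most $\exp((6n)^{3n}(r+1))$ solutions without vanishing subsums in a subgroup of $(\mathbb C^*)^n$ of rank $r$.

\begin{lemma}[Bounded multiplicity]\label{Lem:ESS}
For every $r$ there is $N(r)$ such that an $r$-product meets at most $N(r)$ conjugacy classes of any given positive length.
\end{lemma}

\begin{proof}
We use induction on $r$. Lift all elements to $\mathrm{SL}_2(\R)$ so that $A_i$ has eigenvalues $\alpha_i^{\pm1}$ with $\alpha_i>1$. For $\mathbf n\in\Z^r$ put $h(\mathbf n)=A_1^{n_1}B_1\cdots A_r^{n_r}B_r$. The length fixes the trace up to sign. The equation $\operatorname{tr}h(\mathbf n)-t=0$ is a vanishing linear combination of $1$ and the monomials $\prod\alpha_i^{\pm n_i}$.

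For each solution, partition the nonzero terms into minimal vanishing subsums. By \cite{ESS}, the number of possibilities for the partition and for the ratios of the terms within its blocks is bounded in terms of $r$. Apart from boundedly many solutions, every solution $\mathbf n$ therefore shares these data with another solution $\mathbf n+\mathbf d$. Then $\mathbf n+j\mathbf d$ is a solution for all $j\in\Z$.

If $d_i\ne0$, then $\alpha_i^{-j|d_i|}A_i^{jd_i}$ tends to a spectral projection $\Pi_i$ of $A_i$ as $j\to\infty$. Divide the trace by $\prod\alpha_i^{j|d_i|}$ and pass to the limit. We get a cyclic product of rank one matrices with trace zero. So there are cyclically consecutive indices $i,i'$ in the support of $\mathbf d$ with the following property: the part $C\in\Gamma$ of the cyclic word $h(\mathbf n)$ between $A_i^{n_i}$ and $A_{i'}^{n_{i'}}$ maps the image of $\Pi_{i'}$ to the kernel of $\Pi_i$.

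Thus $CA_{i'}C^{-1}$ and $A_i$ share a fixed point, and so they generate the same maximal cyclic subgroup of $\Gamma$. Such a subgroup is its own normalizer. If $i=i'$, then $h(\mathbf n)$ is conjugate to a power of $A_i$, which leaves at most two classes of the given length. If $i\ne i'$, then $A_i^{n_i}CA_{i'}^{n_{i'}}$ lies in a coset $\langle A_i\rangle C_{ii'}$ which depends only on $i$ and $i'$. In that case $h(\mathbf n)$ is conjugate into one of at most $r^2$ shorter products.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Partners}}
By Lemma~\ref{Lem:ESS}, it suffices to represent all the partners by elements of boundedly many $r$-products with bounded $r$. Bounds may depend on $K$ but not on $q$. There are two cases.

\smallskip
\emph{Case 1: some chain recurrence class of $\cA$ is not a closed orbit.} Let $\Lambda$ be this class. An adapted geodesic has length $O(q)$ and excess $O(qe^{-\alpha q})$. So does any partner $\gamma'$. Apply Lemma~\ref{Lem:Dist}, and then Lemma~\ref{Lem:Gaps}(iv) for $\cA$. For some fixed $c>0$, every point of $\gamma'$ is within $e^{-cq}$ of some $y_ia_t$ with $|t|\le q$.

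Cut these orbit segments into boundedly many pieces of length at most $cq/100$. Let $Y\subset G$ consist of one lift of the initial point of each piece. Sample a lift of $\gamma'$ at boundedly many points, at most $cq/100$ apart, over one period. Comparing successive samples, we represent $\gamma'$ by a product of boundedly many elements of the sets
\[
 T(y,y')=\Gamma\cap\bigl\{y\,\theta a_t\,y'^{-1}:\ d(\theta,1)\le e^{-0.9cq},\ |t|\le cq/50\bigr\},\qquad y,y'\in Y .
\]
Fix $h\in T(y,y')$. The commutator of two elements of $T(y,y')h^{-1}$ moves $y$ by at most $e^{-cq/2}$. For large $q$ it is therefore trivial. Commuting elements of $\Gamma$ lie in a cyclic group, so $T(y,y')\subset\langle A\rangle h$ for some primitive $A$. This gives the required products.

\smallskip
\emph{Case 2: every chain recurrence class of $\cA$ is a closed orbit.} There are finitely many classes. Otherwise they would have a chain transitive Hausdorff limit, which must be a closed orbit, whereas closed orbits are isolated invariant sets.

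Let $\gamma_0$ be one of the classes. Let $\Lambda$ be the union of $\gamma_0$ and any one orbit of the geodesic flow homoclinic to it. This set is chain transitive. Away from $\gamma_0$ it is transversally discrete. In a chart on $\gamma_0$ it lies on one half of the $s$-axis and one half of the $u$-axis. By \eqref{eq:cross}, it is monotone.

A $Ke^{-q}$-chain in $\Lambda$ can change its local branch only within distance $O(e^{-q})$ of $\gamma_0$. A passage along the homoclinic orbit therefore takes time at least $2q-O(1)$. So an adapted geodesic makes boundedly many passages. The integral of $E$ along the homoclinic orbit is finite, and hence adapted geodesics and their partners have bounded excess.

Let $O$ be a union of disjoint open tubular neighbourhoods of the chain recurrence classes. We claim that a closed geodesic of bounded excess leaves $O$ only during boundedly many unit time intervals. If not, the pigeonhole principle gives orbit segments along which the integral of $E$ tends to zero, and which contain more and more $1$-separated visits to the complement of $O$. Away from their ends these segments approach $\cA$, and among the visits there we can find two arbitrarily close ones. Then $\cA$ has a chain recurrent point outside $O$, which is impossible.

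A partner thus consists of boundedly many arcs in $O$ and boundedly many arcs of bounded length. Each component of $O$ has cyclic fundamental group. So all partners are represented in finitely many fixed products. \qed

\section{A bounded family of test geodesics}\label{Sec:Test}

\begin{prop}[Test geodesics]\label{Prop:Test}
Let $\Lambda$ be monotone, chain transitive, and not a closed orbit. There are an integer $K$ and, for all large integers $q$, sets $\cT_q$ of at most $K$ closed geodesics $(K,q)$-adapted to $\Lambda$, with the following property. If $\Delta_0H=\lambda H$ with $\lambda>0$, and the periods of $H$ vanish on $\cT_q$ for infinitely many $q$, then $H=0$.
\end{prop}

Throughout this section $\delta=e^{-q}$ and $H$ is real. We construct $\cT_q=\cT_q'\cup\cT_q''$ from $\Lambda$ alone. Constants in the estimates for $H$ may depend on $H$, but not on $q$.

\subsection{A Liv\v sic step}

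\begin{lemma}[A primitive on $\Lambda$]\label{Lem:Liv}
There are sets $\cT_q'$ of boundedly many closed geodesics, each shadowing a closed $\delta$-chain of duration $O(q)$, with the following property. If the periods of a smooth function $H$ vanish on $\cT_q'$ for infinitely many $q$, then $H=Xf$ on $\Lambda$ for a Lipschitz function $f\colon\Lambda\to\R$.
\end{lemma}

\begin{proof}
Along the two geodesics of a gap, $H$ has a primitive whose values on the two geodesics are asymptotic at their common end. It is unique up to a constant. Its increment across the gap, measured on the transversal $xk(Z_x)$, is bounded by a constant times the width. Summing these increments along $Z_x$ and extending along the flow, we obtain a local Lipschitz solution $f_x$ of $Xf_x=H$ on $\wt\Lambda$. The difference of two such solutions is Lipschitz, flow-invariant, and has no increment across gaps. By Lemma~\ref{Lem:Gaps}(i), it is constant on any small ball where both are defined.

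Cover $\Lambda$ by finitely many much smaller balls, and let $\mathcal N$ be the nerve of this cover. The constant differences form a cocycle, with a class $c(H)\in H^1(\mathcal N;\R)$. A closed $\delta$-chain of duration $T$ defines an integral homology class $z$ of $\mathcal N$ of norm $O(T)$. Its shadowing geodesic has period
\begin{equation}\label{eq:hom}
 \langle c(H),z\rangle+O(\delta T).
\end{equation}

The span in $H_1(\mathcal N;\R)$ of the classes of closed $\delta$-chains decreases with $\delta$. So it equals a fixed space $\mathcal L$ for $\delta\le\delta_0$. By Lemma~\ref{Lem:Short}(i), for large $q$ we can choose a basis of $\mathcal L$ represented by closed $\delta$-chains of duration $O(q)$. Let $\cT_q'$ consist of their shadowing geodesics.

If the periods vanish on $\cT_q'$, then by \eqref{eq:hom} the class $c(H)$ takes values $O(q\delta)$ on this basis. The basis consists of lattice vectors of norm $O(q)$. By Cramer's rule, the restriction of $c(H)$ to $\mathcal L$ has norm $O(q^C\delta)$. Since $q$ can be arbitrarily large, the restriction is zero. Continuation of one local solution along $\delta_0$-chains is therefore single-valued. By chain transitivity it defines $f$ on all of $\Lambda$.
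\end{proof}

\subsection{The obstruction attached to a gap}
Suppose now that $H\ne0$, that $\Delta_0H=\lambda H$ with $\lambda>0$, and that $H=Xf$ on $\Lambda$ with $f$ Lipschitz. For $x\in\wt\Lambda$ there is a unique smooth function $\Psi_x$ on $\{xk(s,u)a_t:|su|<\frac12,\ t\in\R\}$ such that
\[
 X\Psi_x=H,\qquad\Omega\Psi_x=-\lambda\Psi_x,
\]
and
\begin{equation}\label{eq:data}
\begin{aligned}
 \Psi_x(xn_s)&=f(x)-\int_0^\infty\bigl(H(xn_sa_t)-H(xa_t)\bigr)dt,\\
 \Psi_x(x\bar n_u)&=f(x)+\int_{-\infty}^0\bigl(H(x\bar n_ua_t)-H(xa_t)\bigr)dt .
\end{aligned}
\end{equation}
Indeed, let $\Psi^0$ be the solution of $X\Psi^0=H$ which vanishes at $t=0$. Then $(\Omega+\lambda)\Psi^0$ is flow-invariant. So $\Psi_x-\Psi^0$ must solve a Goursat problem for $(1-su)^2\partial_s\partial_u+\lambda$ with data on the two axes. This is a Volterra equation, and it has a unique solution.

By uniqueness, $\Psi_x$ depends only on the geodesic through $x$, and it is $\Gamma$-equivariant. The data \eqref{eq:data} are uniformly smooth near the origin. They are $\frac12$-H\"older in $x$, since moving $x$ by $r$ changes the integrands by $O(\min(e^{-|t|},re^{|t|}))$. Hence $|\Psi_x-\Psi_y|\le Cd(x,y)^{1/2}$ on a ball of fixed radius around $x$.

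For a fork $v$ and a join $w$, define the \emph{gap functions}
\[
 D_v=\Psi_{v\bar n_1}-\Psi_v,\qquad D_w=\Psi_{wn_1}-\Psi_w .
\]
They are flow-invariant. For close $x,y\in\wt\Lambda$ we have, near $x$,
\begin{equation}\label{eq:gapsum}
 \Psi_y-\Psi_x=\sum_\nu\pm D_\nu ,
\end{equation}
where $\nu$ runs over the gaps between $x$ and $y$. To see this, cut at the gaps of width at least $e^{-j}$. By Lemma~\ref{Lem:Gaps}, this leaves $O(j)$ pieces of diameter $O(e^{-j})$. They contribute $O(je^{-j/2})$, and we let $j\to\infty$.

If $\gamma$ shadows a closed chain $(x_j)$, and $p$ is the lift of $\gamma$ which follows a lift of the chain, then telescoping gives the exact formula
\begin{equation}\label{eq:period}
 I_\gamma(H)=-\sum_j\bigl(\Psi_{x_{j+1}}-\Psi_{x_j}\bigr)(p).
\end{equation}

\begin{lemma}[Finite order of vanishing]\label{Lem:Order}
For every fork $v$ there are an integer $m=m_v\ge1$ and $c\ne0$ such that, in the chart at $v$ and for small $|s|$ and $|su|$,
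\begin{equation}\label{eq:order}
\begin{gathered}
 \partial_sD_v=s^{m-1}\bigl(c+O(|s|+|su|)\bigr),\\
 \partial_uD_v=O(|s|^{m+1}),\qquad \partial_s\partial_uD_v=O(|s|^m).
\end{gathered}
\end{equation}
The same holds for joins, with $s$ and $u$ interchanged. After adding a constant to $f$, we may assume that $m_v\ge2$ for one given fork.
\end{lemma}

\begin{proof}
Write $D=D_v$. The orbits of $v$ and $v\bar n_1$ are backward asymptotic and $f$ is continuous, so \eqref{eq:data} gives $D(0,u)=0$. The equation $\Omega D=-\lambda D$ becomes
\[
 D(s,u)=D(s,0)-\lambda\int_0^s\!\!\int_0^u\frac{D(s',u')}{(1-s'u')^2}\,du'\,ds' .
\]
If $D(s,0)=O(|s|^n)$, then taking suprema over the rectangle of integration gives $D=O(|s|^n)$ for small $|s|$ and $|su|$. If $D(s,0)$ vanishes to a finite order $m$ at $s=0$, differentiation of the equation now gives \eqref{eq:order}. Otherwise $D$ vanishes to infinite order at the point $(0,1)$. We show that this forces $H=0$.

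Put $\Psi=\Psi_v$ and $v_u=v\bar n_u$. For $j\ge1$ and $0\le u\le1$, let
\[
 \mu_j(u)=S^j\Psi(v_u)+\int_0^\infty e^{-jt}S^jH(v_ua_t)\,dt .
\]
By \eqref{eq:data}, $\mu_j(0)=0$ and $\mu_j(1)=-S^jD(v_1)=0$. Since $XS^j=S^j(X+j)$,
\begin{equation}\label{eq:mu}
 e^{-jT}S^j\Psi(v_ua_T)=\mu_j(u)-\int_T^\infty e^{-jt}S^jH(v_ua_t)\,dt .
\end{equation}
The $u$-derivative of the left-hand side is $e^{-(j-1)T}US^j\Psi(v_ua_T)$. From $US=\Omega-X^2-X$ we get
\begin{equation}\label{eq:lower}
 US^j\Psi=-\bigl(\lambda+j(j-1)\bigr)S^{j-1}\Psi-S^{j-1}(X+2j-1)H .
\end{equation}
Letting $T\to\infty$, we obtain $\mu_j'=-(\lambda+j(j-1))\mu_{j-1}$ for $j\ge2$. So the successive primitives of $\mu_1$ all vanish at both $0$ and $1$. Thus all moments of the continuous function $\mu_1$ on $[0,1]$ vanish, and $\mu_1=0$.

By \eqref{eq:mu}, $S\Psi$ is then bounded on the set $\{v_ua_T:0\le u\le1,\ T\ge0\}$. By \eqref{eq:data}, so is $U\Psi$. Applying $U$ to \eqref{eq:lower} with $j=1$, we see that $U^2S\Psi$ is bounded. The set is a union of $U$-orbit segments of length at least $1$, so interpolation shows that $US\Psi$ is bounded. By \eqref{eq:lower} again, $\Psi$ is bounded.

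Hence $\int_0^TH(v_ua_t)\,dt$ is bounded in $T$. Every closed geodesic is forward asymptotic to some $v_u$, because $\Gamma$-orbits are dense in $\partial\Hy$. So all periods of $H$ vanish, and $H=0$ by (F2). This contradiction proves \eqref{eq:order}. Time reversal gives the statement for joins.

Finally, adding $\kappa$ to $f$ adds $\kappa R_x$ to $\Psi_x$. Here $R_x$ is the flow-invariant solution of $\Omega R_x=-\lambda R_x$ which equals $1$ on both axes of the chart at $x$. In the chart at $v$, the equation gives $\partial_sR_v(0,u)=-\lambda u$ and $\partial_sR_{v\bar n_1}(0,u)=-\lambda(u-1)$. So $\partial_sD(0,0)$ changes by $\lambda\kappa$, and we can make it vanish.
\end{proof}

\subsection{Four geodesics for each pair of gaps}\label{SSec:Four}
We now construct $\cT_q''$. Nothing in this subsection depends on $H$.

The \emph{offset} of a geodesic from a fork $v$ is its coordinate $|s|$ in the chart at $v$. Its offset from a join $w$ is $|u|$ in the chart at $w$. A \emph{rectangle} of geodesics is a product of two disjoint closed arcs of $\partial\Hy$. Call it \emph{admissible} if its Liouville measure is at most $\delta^2$ and two opposite corners belong to $\wt\Lambda$. For a gap $\nu$, let $\sigma_\nu$ be the supremum of the offsets from $\nu$ over all admissible rectangles which contain the segment spanned by $\nu$. This number depends only on $q$ and on the $\Gamma$-orbit of $\nu$.

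\begin{lemma}[Size of the offsets]\label{Lem:Offset}
There is $C_1$ such that $\delta^{C_1}\le\sigma_\nu\le8\delta^2$ for all gaps $\nu$ and all large $q$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat a fork $v$. In the chart at $v$, the rectangles in question contain $\{0\}\times[0,1]$. The part between the origin and a corner $(s,u)$ has measure $|\log(1-su)|$. So the product of the two side lengths is at most $8\delta^2$, which gives the upper bound.

By Lemma~\ref{Lem:Short}, there are a join $w$ and a $\delta^2$-chain of duration $O(q)$ from $wa_q$ to $va_{-2q}$. Lift the chain, follow it backwards, and write its points as $va_{-t}k(s,u)$. We start with $s=u=0$. While $|s|\le\delta$, we have $u=O(\delta^2)$, and $s$ varies continuously apart from jumps of size $O(\delta^2)$. Stop when $|s|$ first reaches $\delta/4$. If this never happens, replace the final point $wa_q$ by $wn_1a_q=wa_qn_\delta$.

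In both cases we get a point of $\wt\Lambda$ with $\delta/4\le|s|\le2\delta$, $u=O(\delta^2)$ and $2q\le t=O(q)$. Together with the fork it spans an admissible rectangle, of measure $O(\delta^3)$. Its offset is $|s|e^{-t}\ge\delta^{C_1}$.
\end{proof}

Put $\eta=\delta^{C_1}$ and $T=C_1q$, and fix a point $o\in\Lambda$. Let $v$ be a fork and $w$ a join. Write $v_i=v\bar n_i$ and $w_j=wn_j$ for $i,j\in\{0,1\}$.

Choose an admissible rectangle $Q$ containing $v$ whose largest offset is at least $\sigma_v/2$. This offset is attained at a corner $z$ which belongs to $\wt\Lambda$. Choose $t_0$ so that $z$ has $|s|=\delta$ in the chart at $va_{-t_0}$. Then $q-3\le t_0=O(q)$, and both sides of $Q$ have length $O(\delta)$ in this chart. We regard $z$ as a vector within $O(\delta)$ of $va_{-t_0}$.

For $i,j\in\{0,1\}$, form a closed chain from four stages.
\begin{enumerate}
\item[(1)] Follow an $\eta$-chain from $o$ to $w_j$, depending only on $j$.
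\item[(2)] Follow $w_j$ for time $T$ and jump to $w_0a_T$. Follow a fixed $\eta$-chain to $za_{-1}$, and flow to $z$. Jump to $v_ia_{-t_0}$, and flow to $v_i$. Let $\tau\ge T$ be the duration of this stage.
\item[(3)] Follow an $\eta$-chain from $v_i$ to $o$, depending only on $i$.
\item[(4)] Follow a fixed $\eta$-chain from $o$ to $o$ of duration at least $\tau$.
\end{enumerate}
The jump at $z$ has size $O(\delta)$. All other jumps have size $O(\eta)$. By Lemma~\ref{Lem:Short}, the total duration can be taken to be $O(q)$. Let $\gamma_{ij}$ be the shadowing geodesic.

The set $\cT_q''$ consists of these four geodesics for each pair $(v,w)$ modulo $\Gamma\times\Gamma$, and of those given by the time-reversed construction, in which forks and joins exchange roles. Its cardinality is bounded by Lemma~\ref{Lem:Gaps}(ii).

\subsection{Proof of Proposition~\ref{Prop:Test}}
Suppose that $H\ne0$ has vanishing periods on $\cT_q$ for infinitely many $q$. Lemmas~\ref{Lem:Liv} and~\ref{Lem:Order} provide $f$, the gap functions and their orders $m_\nu$. Consider only such $q$, and put
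\[
 \omega=\max_\nu\sigma_\nu^{m_\nu-1}\in(0,1].
\]
Fix a pair $(v,w)$ and put $\epsilon=e^{-\tau}$. We insert \eqref{eq:period} into
\begin{equation}\label{eq:alt}
 I_{\gamma_{11}}(H)-I_{\gamma_{10}}(H)-I_{\gamma_{01}}(H)+I_{\gamma_{00}}(H)=0 .
\end{equation}
The jump from $w_j$ to $w_0$ gives the term $-jD_w$. The jump from $z$ to $v_i$ gives $(\Psi_{v_0}-\Psi_z)+iD_v$. We call all terms other than $-jD_w$ and $iD_v$ \emph{ordinary}. There are $O(q)$ of them. For each jump we fix a lift, and write $p_{ij}$ for the lift of $\gamma_{ij}$ which follows the chain through it.

\smallskip
\emph{Step 1: derivatives of ordinary terms.} Let $F$ be an ordinary term. By \eqref{eq:gapsum}, it is a sum of functions $\pm D_\nu$ over gaps of total width $O(\delta)$. We work in the chart at the jump, on the smallest coordinate rectangle containing the geodesics $p_{ij}$ which pass there. All coordinates are $O(\delta)$.

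On this rectangle, the offset from each gap $\nu$ in the sum is at most $2\sigma_\nu$. Indeed, at a jump of size $O(\eta)$ the offset is $O(\eta\delta)$, and $\eta\le\sigma_\nu$. At the jump from $z$, the gap lies in $Q$, so the offset is at most $\sigma_\nu$ on $Q$. By (F1), the $p_{ij}$ are within $O(\eta)$ of $Q$, and this adds only $O(\eta\delta)$.

Let $\nu$ be a fork of width $r$. Up to M\"obius maps close to the identity, passing to the chart at $\nu$ multiplies $s$ by $r$ and $u$ by $1/r$. In particular, the offset is $O(r\delta)$. By \eqref{eq:order}, the derivatives $\partial_sD_\nu$, $\partial_uD_\nu$ and $\partial_s\partial_uD_\nu$ in the chart at the jump are therefore all $O(r\sigma_\nu^{m_\nu-1})$. The same holds for joins. Summing over the gaps gives
\begin{equation}\label{eq:ord}
 |\partial_sF|+|\partial_uF|+|\partial_s\partial_uF|=O(\delta\omega).
\end{equation}

\smallskip
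\emph{Step 2: each ordinary term contributes $O(\epsilon\delta\omega)$ to \eqref{eq:alt}.} A jump in stage (1) occurs for one value of $j$ and contributes $\pm(F(p_{1j})-F(p_{0j}))$. These two geodesics stay together through stage (4) in the past and through stage (2) in the future. So their coordinates differ by $O(\epsilon)$, and \eqref{eq:ord} applies. Stage (3) is symmetric.

An ordinary jump in stage (2) occurs in all four chains. Let it divide the stage into durations $\tau_1$ and $\tau_2$, with $\tau_1+\tau_2=\tau$. Changing $j$ changes $s$ by $O(e^{-\tau_1})$ and, because of stage (4), changes $u$ by $O(\epsilon)$. Changing $i$ changes $u$ by $O(e^{-\tau_2})$ and $s$ by $O(\epsilon)$. So the four points $p_{ij}$ are within $O(\epsilon)$ of the corners of a coordinate rectangle of area $O(\epsilon)$. By \eqref{eq:ord}, the alternating sum of the values of $F$ is $O(\epsilon\delta\omega)$. Stage (4) is treated in the same way, with $i$ and $j$ exchanged.

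It follows from \eqref{eq:alt} that
\begin{equation}\label{eq:main}
 |D_v(p_{11})-D_v(p_{10})|=|D_w(p_{11})-D_w(p_{01})|+O(q\epsilon\delta\omega).
\end{equation}

\smallskip
\emph{Step 3: the two main terms.} In the chart at $v$, the geodesics $p_{10}$ and $p_{11}$ have $u=1+O(\eta)$. Their $s$-coordinates are within $O(\eta\delta)$ of that of $z$. So these coordinates have the same sign and are comparable to $\sigma_v$.

In the chart at $w$, the backward endpoints of these two geodesics are $s=O(\delta)$ and $s=1+O(\delta)$. The vector $v_1$ is reached after time $\tau+O(1)$ along $p_{10}$. Hence, in the chart at $v$, the difference of the two $s$-coordinates is comparable to $\epsilon$. The $u$-coordinates differ by $O(\epsilon)$, because of stage (4). By \eqref{eq:order},
\[
 |D_v(p_{11})-D_v(p_{10})|\asymp\epsilon\,\sigma_v^{m_v-1}.
\]

Similarly, in the chart at $w$ the $u$-coordinates of $p_{01}$ and $p_{11}$ differ by an amount comparable to $\epsilon$, and their $s$-coordinates differ by $O(\epsilon)$. Both geodesics are within $O(\delta)$ of $wa_T$, so their offsets are $O(\eta\delta)=O(\delta\sigma_w)$. Therefore
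\[
 |D_w(p_{11})-D_w(p_{01})|\ \begin{cases}\asymp\epsilon&\text{if }m_w=1,\\ =O(\epsilon\delta\omega)&\text{if }m_w\ge2.\end{cases}
\]

\smallskip
\emph{Step 4: conclusion.} First let $v$ be the fork for which we arranged $m_v\ge2$. The left-hand side of \eqref{eq:main} is then $o(\epsilon)$, and so is the error term. Hence $m_w\ge2$ for every join $w$. Now \eqref{eq:main} gives
\[
 \sigma_v^{m_v-1}=O(q\delta\omega)\qquad\text{for every fork }v .
\]
In particular, every fork has $m_v\ge2$. The time-reversed test geodesics then give the same estimate for every join. Thus $\omega=O(qe^{-q}\omega)$, which is impossible for large $q$. \qed

\section{Proofs of Theorems~\ref{Thm:A}, \ref{Thm:B} and \ref{Thm:D}}\label{Sec:Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm:D}]
Let $\mathcal F$ be the set of functions with the given unmarked period spectrum. They have the same constant component, since $I_\gamma(\rho_0)=\rho_0\ell(\gamma)$. If they are all constant, we are done. Otherwise, by (F2), there is $\lambda>0$ such that $\rho_\lambda\ne0$ for all $\rho\in\mathcal F$.

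By (F2), finitely many periods determine an element of the finite-dimensional eigenspace of $\lambda$. For a fixed $\gamma$, the period $I_\gamma(\rho_\lambda)$ takes finitely many values on $\mathcal F$, because only finitely many closed geodesics have length $\ell(\gamma)$. So $\rho_\lambda$ takes finitely many values. It suffices to show that, for each $V\ne0$, the set
\[
 \mathcal F_V=\{\rho\in\mathcal F:\rho_\lambda=V\}
\]
is finite.

Take $\Lambda$ from Proposition~\ref{Prop:Partners}. Take $K$ and $\cT_q$ from Proposition~\ref{Prop:Test}, and then $N$ from Proposition~\ref{Prop:Partners}. Fix $\rho^*\in\mathcal F_V$. For $\rho\in\mathcal F_V$ and any closed geodesic $\gamma$, there is a closed geodesic $\gamma^*$ of the same length with $I_\gamma(\rho_\mu)=I_{\gamma^*}(\rho^*_\mu)$ for all $\mu$. The case $\mu=\lambda$ shows that $\gamma^*$ is a partner of $\gamma$. Hence, for each large $q$, the array
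\[
 \bigl(I_\gamma(\rho_\mu)\bigr)_{\gamma\in\cT_q,\ \mu\ge0}
\]
takes at most $N^K$ values as $\rho$ ranges over $\mathcal F_V$.

Suppose that $\mathcal F_V$ has $N^K+1$ distinct elements. Then two of them, $\rho$ and $\rho'$, have the same array for infinitely many $q$. Proposition~\ref{Prop:Test} gives $\rho_\mu=\rho'_\mu$ for every $\mu>0$. Thus $\rho=\rho'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
By Theorem~\ref{Thm:C}, the conformal factors of all the surfaces in either assertion have the same unmarked period spectrum. In particular, the underlying hyperbolic surfaces have the same length spectrum with multiplicities. By McKean's theorem \cite{McK}, they fall into finitely many isometry classes. On each of these hyperbolic surfaces, Theorem~\ref{Thm:D} leaves finitely many conformal factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
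We use primes for the objects associated with $g'$. The two metrics have the same discrete set of lengths, and $e^{-\eps}\le L'(\gamma)/L(\gamma)\le e^\eps$. So for any given $L_0$ and small $\eps$, we have $\cC'_L=\cC_L$ as sets of conjugacy classes for all $L\le L_0$. The identity map is $e^{2\eps}$-quasiconformal, so $e^{-2\eps}\le\ell'(\gamma)/\ell(\gamma)\le e^{2\eps}$ by Wolpert's inequality \cite{Wol}.

Fix a length $L$. Consider the equations
\[
 \sum_{\gamma\in\cC_L}\frac1{n(\gamma)}\Bigl(\frac1{x_\gamma^m-1}-\frac1{e^{m\ell(\gamma)}-1}\Bigr)=0,\qquad m\in\cS(L),
\]
in real unknowns $x_\gamma>1$. Letting $m\to\infty$ and removing the leading exponentials one at a time, we see that every solution satisfies $\{x_\gamma\}=\{e^{\ell(\gamma)}\}$ as sets. By Hilbert's basis theorem, finitely many of the equations imply the others.

For small $\eps$, the numbers $x_\gamma=e^{\ell'(\gamma)}$ satisfy these finitely many equations, because $\cB'(mL)=\cB(mL)$ by \eqref{eq:mass}. Since $\ell'(\gamma)$ is close to $\ell(\gamma)$, it follows that $\ell'=\ell$ on $\cC_L$.

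Finitely many hyperbolic lengths determine a point of Teichm\"uller space. So for small $\eps$, after a diffeomorphism isotopic to the identity, $g'$ is conformal to $g$. By Theorem~\ref{Thm:A}, it is then one of finitely many metrics. Decreasing $\eps$ once more excludes those whose marked length spectrum differs from that of $g$. The remaining ones are isometric to $g$, by the theorem of Otal and Croke \cite{Ot,Cr}.
\end{proof}

\begin{thebibliography}{DDRO}

\bibitem[Ber]{Ber} P.~B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem[BS]{BS} J.~Birman and C.~Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).

\bibitem[BR]{BR} J.~Bochi and M.~Rams, \emph{The entropy of Lyapunov-optimizing measures of some matrix cocycles}, J. Mod. Dyn. 10 (2016).

\bibitem[Bon]{Bon} F.~Bonahon, \emph{Transverse H\"older distributions for geodesic laminations}, Topology 36 (1997).

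\bibitem[Con]{Con} C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conf. Ser. in Math. 38, Amer. Math. Soc., 1978.

\bibitem[CRRZ]{CRRZ} P.~Corvaja, A.~Rapinchuk, J.~Ren and U.~Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022).

\bibitem[Cr]{Cr} C.~Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990).

\bibitem[DDRO]{DDRO} J.~DeWitt, S.~Durham, J.~Marshall Reber and T.~A.~O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[DK]{DK} K.~Drach and V.~Kaloshin, \emph{Prevalence of sparsity for negatively curved metrics}, arXiv:2610.12351.

\bibitem[DG]{DG} J.~J.~Duistermaat and V.~Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

\bibitem[ESS]{ESS} J.-H.~Evertse, H.~P.~Schlickewei and W.~M.~Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. 155 (2002).

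\bibitem[GS]{GS} R.~Gao and W.~Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv:2206.05467.

\bibitem[Gui]{Gui} V.~Guillemin, \emph{Wave-trace invariants}, Duke Math. J. 83 (1996).

\bibitem[GK]{GK} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

\bibitem[Had]{Had} J.~Hadamard, \emph{Lectures on Cauchy's problem in linear partial differential equations}, Yale Univ. Press, 1923.

\bibitem[H\"or]{Hor} L.~H\"ormander, \emph{Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients}, Comm. Pure Appl. Math. 24 (1971).

\bibitem[Hum]{Hum} T.~Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem[HK]{HK} S.~Hurder and A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

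\bibitem[ISZ]{ISZ} A.~Iantchenko, J.~Sj\"ostrand and M.~Zworski, \emph{Birkhoff normal forms in semi-classical inverse problems}, Math. Res. Lett. 9 (2002).

\bibitem[LT]{LT} A.~O.~Lopes and Ph.~Thieullen, \emph{Sub-actions for Anosov flows}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[McK]{McK} H.~P.~McKean, \emph{Selberg's trace formula as applied to a compact Riemann surface}, Comm. Pure Appl. Math. 25 (1972); correction, ibid. 27 (1974).

\bibitem[OPS]{OPS} B.~Osgood, R.~Phillips and P.~Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988).

\bibitem[Ot]{Ot} J.-P.~Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[Sar]{Sar} P.~Sarnak, \emph{Determinants of Laplacians; heights and finiteness}, in: Analysis, et cetera, Academic Press, 1990.

\bibitem[Sha]{Sha} V.~Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Siberian Math. J. 50 (2009).

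\bibitem[Sun]{Sun} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985).

\bibitem[Vig]{Vig} M.-F.~Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980).

\bibitem[WX]{WX} Y.~Wang and Y.~Xue, \emph{The Brownian loop measure on Riemann surfaces and applications to length spectra}, arXiv:2406.09108.

\bibitem[Wol]{Wol} S.~Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\bibitem[Z1]{Z1} S.~Zelditch, \emph{Wave invariants for non-degenerate closed geodesics}, Geom. Funct. Anal. 8 (1998).

\bibitem[Z2]{Z2} S.~Zelditch, \emph{Pluri-potential theory on Grauert tubes of real analytic Riemannian manifolds, I}, arXiv:1107.0463.

\end{thebibliography}

\end{document}
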